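# The SYK partition function at every temperature: complete 1/N expansion, absence of zeros, and fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** He proved that the free energy of the Sachdev–Ye–Kitaev model converges to the Schwinger–Dyson value at every fixed temperature. For each fixed even $q\ge4$, we replace this limit by a complete asymptotic expansion in $1/N$, valid on a complex neighbourhood of the whole real $\beta$-axis. Its constant term is the one-loop determinant of the ladder kernel. We also prove that with high probability the partition function has no zeros on compact subsets of this neighbourhood, and that the free energy satisfies a central limit theorem at every temperature.

## 1. Introduction

Fix an even $q\ge4$ and let $N\to\infty$ through even integers. Let $\psi_1,\dots,\psi_N$ be Hermitian matrices of size $2^{N/2}$ with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. Write $\psi_S$ for the increasing product over a set $S$. Put $M=\binom Nq$ and
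$$H=\varkappa\sum_{|A|=q}J_A\Psi_A,\qquad \Psi_A=\mathrm i^{q/2}\psi_A,\qquad \varkappa^2=\frac{(q-1)!}{2^qN^{q-1}},$$
where the $J_A$ are independent standard Gaussians. With $\operatorname{tr}$ the normalized trace, set
$$Z(\beta)=\operatorname{tr}e^{\beta H},\qquad \mathcal Z(\beta)=\mathbb EZ(\beta).$$

The only result about the model that we import is the following deterministic fact.

**Fact** ([He, Lemma 2.4]). *For each $\beta\ge0$ there is exactly one function on $[0,1]$ of the form*
$$G_\beta(t)=\int\frac{\cosh(x(1/2-t))}{2\cosh(x/2)}\,\mu(dx),\qquad \mu\text{ a probability measure on }[0,\infty),\tag{1.1}$$
*that solves $G'=\beta^2\,G^{q-1}*G$. The convolution is over $[0,1]$, with functions extended antiperiodically. The map $\beta\mapsto G_\beta$ is continuous in the uniform norm.*

Put $G_{-\beta}=G_\beta$. The Schwinger–Dyson pressure is given by $p_{\rm SD}(0)=0$ and $p_{\rm SD}'(\beta)=\frac\beta q\int_0^1G_\beta^q$.

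Write $G(t,s)=G_\beta(t-s)$, an antisymmetric kernel, and $\Delta=\{(t,s):0\le s\le t\le1\}$. For $x=(t,s)$ and $y=(v,u)$ put
$$W(x,y)=G(t,v)G(u,s)-G(t,u)G(v,s),\qquad V(y)=(q-1)\beta^2G(y)^{q-2}.$$
The kernel $W$ is symmetric in $x,y$. The *ladder operator* $K_\beta=WV$ acts on $L^2(\Delta)$ and is Hilbert–Schmidt.

### Previous results

- Gamarnik, Pernice, Schmidhuber and Zlokapa [GPSZ] proved that the free energy converges at high temperature.
- He [He, Theorem 1.1(i)] proved that $\log\mathcal Z$ and $\mathbb E\log Z$ equal $Np_{\rm SD}(\beta)+o(N)$ for every real $\beta$.
- Schmidhuber and Zlokapa [SZ] also characterize the limit at every real $\beta$, and they estimate local thermal expectations in polynomial time. Their expansion about the Schwinger–Dyson solution involves inverting $1-K_\beta$.
- Anschuetz, Chen, Kiani and King [ACKK] proved that $\log\mathcal Z-\mathbb E\log Z=O(N^{1-q/2})$.
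- Zlokapa [Z] proved that $Z$ has no zeros in a disc about $\beta=0$, with high probability. Zero-freeness at every constant temperature was predicted by Zlokapa and Kiani [ZK]. Basu and Midha [BM] study zeros in the double-scaled regime.
- Kamijima, Nakajima, Noda and Sasaya [KNNS] proved a central limit theorem for $\log Z$ at small $|\beta|$, and left general $\beta$ open.

### Main result

**Theorem.** *Fix an even $q\ge4$.*

**(a)** *For every real $\beta$, all eigenvalues of $K_\beta$ are real and less than $1$.*

*There are an open set $\Omega\subset\mathbb C$ containing $\mathbb R$ and holomorphic functions $p_0,p_1,\dots$ on $\Omega$, with $p_0=p_{\rm SD}$ on $\mathbb R$, such that the following hold for every compact $D\subset\Omega$ and every $m\ge1$.*

**(b)** *Uniformly on $D$,*
$$\mathcal Z(\beta)=\exp\Big(Np_0(\beta)+p_1(\beta)+\frac{p_2(\beta)}N+\dots+\frac{p_m(\beta)}{N^{m-1}}+O(N^{-m})\Big).$$
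*For real $\beta$, with $\det_2$ the Hilbert–Carleman determinant,*
$$p_1(\beta)=-\tfrac12\log{\det}_2(1-K_\beta)-\tfrac{q(q-1)}4\,\beta p_0'(\beta).\tag{1.2}$$

**(c)** *With probability $1-O(N^{-m})$, $Z$ has no zero in $D$. Moreover, with $s(\beta)=\sqrt{q!/2}\,\beta p_0'(\beta)$ and $\xi_N=(2M)^{-1/2}\sum_A(J_A^2-1)$,*
$$\mathbb E\sup_{\beta\in D}\Big|N^{q/2-1}\Big(\frac{Z(\beta)}{\mathcal Z(\beta)}-1\Big)-s(\beta)\xi_N\Big|^2=O(N^{-1}).\tag{1.3}$$

**(d)** *For every real $\beta\ne0$, $\mathbb E\log Z$ has a complete asymptotic expansion in integer powers of $1/N$, and*
$$\mathbb E\log Z=\log\mathcal Z-\tfrac12s(\beta)^2N^{2-q}+O(N^{1-q}),$$
$$N^{q/2-1}(\log Z-\mathbb E\log Z)\Rightarrow\mathcal N(0,s(\beta)^2).$$

Parts (b) and (d) sharpen He's $o(N)$ error to every order. Formula (1.2) is the one-loop determinant of the physics literature [MS]. Part (c) extends the zero-free disc of [Z] along the whole real axis, and (d) removes the temperature restriction in [KNNS].

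To my knowledge, the complex expansion, the proof of (1.2), and the zero-freeness and central limit theorem at all temperatures are new. I claim no priority for (a), or for estimates at real $\beta$ that follow from [SZ]. The proof gives no explicit width for $\Omega$, and it does not treat growing $q$ or $\beta$.

### Method

Loop equations yield a $1/N$ expansion once one has an a priori concentration bound, as in random matrix theory [BG]. Here the two-point field is not a random variable, so there is no measure to concentrate. Instead, we show that the Schwinger–Dyson equation on a contour with two short real-time folds has only one complex solution compatible with unitarity (§3). Gelfand's spectral radius formula converts this uniqueness into finitely many polynomial identities. These can be used at finite $N$, and they bound centred moments of order up to $cN$ (§4).

Constants $c,C$ are independent of $N$. By the symmetry $J\mapsto-J$ we assume throughout that $b:=\operatorname{Re}\beta\ge0$.

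## 2. Exact identities

A *contour* is a piecewise constant $j:[0,T]\to\mathbb C$ with $\operatorname{Re}j\ge0$ and $z(T)=\beta$, where $z(t)=\int_0^tj$. The *straight contour* has $T=1$ and $j\equiv\beta$. For $t_1\ge\dots\ge t_n$ put
$$\langle\psi_{i_1}(t_1)\cdots\psi_{i_n}(t_n)\rangle=\mathbb E\operatorname{tr}\big(e^{(\beta-z(t_1))H}\psi_{i_1}e^{(z(t_1)-z(t_2))H}\cdots\psi_{i_n}e^{z(t_n)H}\big).$$
For other times, reorder the factors and multiply by the sign of the permutation, keeping the written order at ties. Hölder's inequality gives
$$|\operatorname{tr}(e^{z_0H}D_1e^{z_1H}\cdots D_ne^{z_nH})|\le Z(b)\prod_a\|D_a\|\quad\text{if }\operatorname{Re}z_a\ge0,\ \sum_a\operatorname{Re}z_a=b.\tag{2.1}$$

Let $G_0(t,s)$ equal $\frac12$ for $t\ge s$ and $-\frac12$ otherwise. Let $X$ be the space of continuous antisymmetric complex functions on $[0,T]^2$. Consider a variable $g=G_0+f$ with $f\in X$. A *polynomial* of degree at most $d$ is a function
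$$P(g)=\sum_{k\le d}\int\prod_{a=1}^k2g(x_a)\,d\mu_k(x_1,\dots,x_k),$$
where the $\mu_k$ are finite complex measures. The *mass* of this representation is $\sum_k\|\mu_k\|$. For $d\le N$, define $\Lambda(P)$ by integrating
$$\Lambda\Big(\prod_{a=1}^k2g(t_a,s_a)\Big)=\Big\langle\prod_{a=1}^k\psi_a(t_a)\psi_a(s_a)\Big\rangle .$$

This does not depend on the representation. Indeed, $\Lambda(\prod_af(x_a))$ is continuous, antisymmetric within each pair $x_a$, and symmetric in the pairs. By Stone–Weierstrass and polarization, it is a uniform limit of linear combinations of functions $f^{\otimes k}$ with $f\in X$.

The group $O(N)$ acts on the $\psi_i$ by automorphisms that preserve the trace and the law of $H$. By the first fundamental theorem of invariant theory, a correlation of $2k$ fermions is therefore a linear combination of pairings of their indices. For $k\le N$, we read off each coefficient by giving the pairs distinct indices. This yields
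$$\langle\psi_{i_1}(t_1)\cdots\psi_{i_{2k}}(t_{2k})\rangle=\Lambda\Big(\operatorname{Pf}\big[2\delta_{i_ai_{a'}}\,g(t_a,t_{a'})\big]_{a<a'}\Big).\tag{2.2}$$

Define
$$w_{vu}(t,s)=g(t,v)g(u,s)-g(t,u)g(v,s),\qquad\nabla^r_{vu}P=\partial_\lambda^rP(g+\lambda w_{vu})\big|_{\lambda=0},$$
where the derivative is computed in any representation of $P$. Put
$$\alpha_r=\binom{q-1}rN^{-r}\prod_{l=r+1}^{q-1}\Big(1-\frac lN\Big).$$

**Lemma 1 (loop equation).** *If $P$ has degree at most $N-q$, then*
$$\Lambda(f(t,s)P)=\sum_{r=0}^{q-1}\alpha_r\iint G_0(t,v)j(v)j(u)\,\Lambda\big(g(v,u)^{q-1-r}g(u,s)\nabla^r_{vu}P\big)\,dv\,du.$$

*Proof.* It suffices to take $P=\prod_{a=2}^{k+1}g(t_a,s_a)$. The function $\varphi(t)=\Lambda(f(t,s)P)$ is continuous and piecewise $C^1$. By cyclicity of the trace, $\varphi(T)=-\varphi(0)$. Hence $\varphi(t)=\int G_0(t,v)\varphi'(v)\,dv$.

The commutator $[\psi_1,\Psi_A]$ vanishes unless $A=\{1\}\cup B$ with $1\notin B$, and then it equals $2\mathrm i^{q/2}\psi_B$. Gaussian integration by parts replaces $J_A$ by an insertion of $\varkappa\int j(u)\Psi_A(u)\,du$. Inside the bracket,
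$$\mathrm i^q\psi_B(v)\psi_1(u)\psi_B(u)=\prod_{i\in B}[\psi_i(v)\psi_i(u)]\;\psi_1(u).$$
Therefore
$$\varphi'(v)=\frac{(q-1)!}{N^{q-1}}\sum_B\int j(v)j(u)\Big\langle\prod_{i\in B}\frac{\psi_i(v)\psi_i(u)}2\cdot\frac{\psi_1(u)\psi_1(s)}2\cdot\prod_a\frac{\psi_a(t_a)\psi_a(s_a)}2\Big\rangle du.$$
By (2.2), a site $a\in B\cap\{2,\dots,k+1\}$ contributes $g(v,u)g(t_a,s_a)+w_{vu}(t_a,s_a)$. A given set of $r$ sites lies in $\binom{N-1-r}{q-1-r}$ sets $B$. Summing over the $r$-sets on which $w_{vu}$ is chosen gives $\nabla^r_{vu}P/r!$. The resulting coefficient is $\alpha_r$. ∎

On the straight contour, the same integration by parts gives
$$\mathcal Z'(\beta)=\frac{N\alpha_0\beta}q\,\Lambda\Big(\iint g(v,u)^q\,dv\,du\Big).\tag{2.3}$$

## 3. Rigidity on a folded contour

Fix $\beta_0>0$ and points $\tau_1,\tau_2\in(0,1)$ with $\tau_1-\tau_2$ irrational. At each $\tau_i$, insert into the straight contour an open interval of length $2\ell<2$, called a *fold*. Set $j=\mathrm i$ on its first half and $j=-\mathrm i$ on its second half, as in a Schwinger–Keldysh contour. Times outside the folds are identified with times in $[0,1]$.

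Let $j_0$ be this contour at $\beta=\beta_0$. Define the *defects*
$$\mathcal E(t,s)=f(t,s)-\iint G_0(t,v)j_0(v)j_0(u)\,g(v,u)^{q-1}g(u,s)\,dv\,du.$$
For times $t_1>\dots>t_n$ in a single fold and $h\in\mathbb C^n$, define
$$L=\tfrac12\sum_a|h_a|^2+2\sum_{a<a'}\overline{h_a}\,h_{a'}\,g(t_a,t_{a'}).\tag{3.1}$$

**Proposition 2.** *Let $\ell$ be small enough, depending on $q$ and $\beta_0$. Suppose that $g\in G_0+X$ satisfies $|g|\le\frac12$, that all defects vanish at $g$, and that $\operatorname{Re}L(g)\ge0$ for all $L$ in (3.1). Then $g=G_{\beta_0}$ outside the folds.*

*Proof.* The vanishing of the defects gives $f(T,s)=-f(0,s)$ and
$$\partial_tf(t,s)=j_0(t)\int j_0(u)g(t,u)^{q-1}g(u,s)\,du.\tag{3.2}$$
Constants in this proof do not depend on $g$ or $\ell$.

*Step 1: the folds cancel.* Let $t\mapsto t^*$ be the reflection about the midpoint of one fold. Let $\delta$ be the supremum of $|g(t^*,s)-g(t,s)|$ over $t$ in its first half and $s\notin[t,t^*]$. By (3.2),
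$$g(t^*,s)-g(t,s)=\int_t^{t^*}\!dv\int_0^T\!du\;j_0(v)j_0(u)\,g(v,u)^{q-1}g(u,s).$$
Reflect whichever of $u,v$ is nearer to the midpoint. This involution preserves the domain and the measure, and reverses the sign of $j_0(v)j_0(u)$. It changes the rest of the integrand by at most $q\delta$. So $\delta\le C\ell\delta$, and $\delta=0$ for small $\ell$.

Deleting the folds therefore leaves a continuous antisymmetric $f$ on $[0,1]^2$ that satisfies (3.2) for the straight contour.

*Step 2: analyticity.* Extend this reduced $g$ antiperiodically in both variables. Its restriction to $0<t-s<1$ extends to a continuous function $\gamma$ on the strip $S=\{0\le t-s\le1\}$. It satisfies $\gamma(t,t)=\frac12$, $\gamma(s+1,t)=\gamma(t,s)$, and
$$\partial_t\gamma(t,s)=\beta_0^2\Big[\int_s^t\gamma(t,u)^{q-1}\gamma(u,s)\,du-\int_t^{s+1}\gamma(u,t)^{q-1}\gamma(u,s)\,du\Big].\tag{3.3}$$
The symmetry gives a similar formula for $\partial_s\gamma$.

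Substitute $u=\lambda t+(1-\lambda)s$ in the first integral and $u=\lambda t+(1-\lambda)(s+1)$ in the second. The integrals become $t-s$ and $1-t+s$, respectively, times averages of products of $q$ factors. Each factor is $\gamma$ composed with an affine map $S\to S$ whose linear part is an $\ell^\infty$-contraction. By induction, $\gamma\in C^\infty(S)$.

Let $\Gamma(y)=\sum_n\sup_S\|d^n\gamma\|\,y^n/n!$, using multilinear norms on $(\mathbb C^2,\ell^\infty)$. Then $\Gamma(0)\le\frac12$, and coefficient by coefficient
$$\Gamma'\le4\beta_0^2(1+2y)\Gamma^q.$$
Comparison with the corresponding differential equation gives $\Gamma(\rho)\le1$ for some $\rho=\rho(q,\beta_0)>0$. Thus $\gamma$ extends holomorphically, with $|\gamma|\le1$, to the convex set $U\subset\mathbb C^2$ of points at $\ell^\infty$-distance less than $\rho$ from $S$. The identities above persist on $U$.

*Step 3: the values on the folds.* Take $\ell<\beta_0\rho$. Let $\zeta(t)=\beta_0^{-1}\int_0^tj_0$, extended by $\zeta(t+T)=\zeta(t)+1$. Put $\tilde g(t,s)=\gamma(\zeta(t),\zeta(s))$ for $0<t-s<T$, and extend antiperiodically.

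By (3.3) and Cauchy's theorem, $\tilde g$ also solves (3.2). The difference $g-\tilde g$ lies in $X$ and vanishes when both times are outside the folds. By (3.2) and antisymmetry, its Lipschitz constant is at most $C\|g-\tilde g\|_\infty$. So $\|g-\tilde g\|_\infty\le C\ell\|g-\tilde g\|_\infty$, and $g=\tilde g$ for small $\ell$.

*Step 4: translation invariance.* The hypothesis on $L$ says that the Hermitian matrix with diagonal $\frac12$ and entries $g(t_a,t_{a'})$ above the diagonal is positive semidefinite.

Take times $t^*>s>t$, with $t,s$ in the first half of the fold at $\tau$. By Step 3, $g(t^*,t)=\frac12$. So $(1,0,-1)$ is a null vector of this $3\times3$ matrix, which gives $g(t^*,s)=\overline{g(s,t)}$. In other words,
$$\gamma(\tau+\mathrm iy,\tau+\mathrm iy')=\overline{\gamma(\tau+\mathrm iy',\tau+\mathrm iy)}\qquad(0<y<y'<\ell/\beta_0).$$
By analytic continuation, $\gamma(z,z')=\overline{\gamma(2\tau-\bar z',2\tau-\bar z)}$ on $U$.

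Use this for both $\tau_1$ and $\tau_2$. It follows that $\gamma$ is invariant under translating both arguments by $2(\tau_1-\tau_2)$. It is also invariant under translation by $1$, and these translations generate a dense group. Hence $\gamma(z,z')=\phi(z-z')$, where $\phi$ is holomorphic near $[0,1]$ and $\phi(1-z)=\phi(z)$.

*Step 5: positivity.* Taking all $t_a$ in the first half of a fold shows that $y\mapsto\phi(\mathrm iy)$ is positive definite on an interval about $0$. By Krein's extension theorem and Bochner's theorem, $\phi(\mathrm iy)=\int e^{-\mathrm ixy}\nu(dx)$ there, for a finite positive measure $\nu$.

Since $\phi$ is analytic at $0$, we have $\phi(t)=\int e^{-xt}\nu(dx)$ near $0$. The Laplace transform of a positive measure is singular at each finite endpoint of its interval of convergence, so this formula holds on all of $[0,1]$. Averaging over $t\leftrightarrow1-t$ gives
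$$\phi(t)=\int\frac{\cosh(x(1/2-t))}{2\cosh(x/2)}\,(1+e^{-x})\,\nu(dx).$$
The measure $(1+e^{-x})\nu$ has mass $\phi(0)+\phi(1)=1$. So $\phi$ has the form (1.1), and (3.3) is the Schwinger–Dyson equation. The Fact gives $\phi=G_{\beta_0}$. ∎

For $\beta_0=0$ we use the straight contour and no functionals $L$. Then $\mathcal E=f$, and Proposition 2 is trivial.

## 4. From rigidity to moment bounds

Fix $\beta_0\ge0$, with $\ell$ and the defects as in §3. We evaluate $\Lambda$ on the same contour, but with parameter $\beta$, where $|\beta-\beta_0|\le1$. A *test* is a polynomial
$$R=\frac{1-\lambda L}{1+C_L\lambda^2},\qquad 0<\lambda\le1,\quad C_L=\exp\sum_a|h_a|.$$

**Lemma 3.** *If $Q$ is a product of at most $N$ factors, each a test or of the form $2g(x)$, then $|\Lambda(Q)|\le\mathcal Z(b)$.*

*Proof.* Give each factor its own site. Adjoin $N$ further Majorana matrices $\eta_i$ and put $S_i=\mathrm i\eta_i\psi_i$. These are commuting Hermitian unitaries. The $\eta_i$ commute with $H$, and cancelling them in pairs produces exactly the sign in the definition of $\langle\cdot\rangle$. So we may compute $\Lambda$ by replacing $2g(t,s)$, $t\ge s$, at site $i$ with insertions of $S_i$ at times $t$ and $s$, with no signs.

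For a test at site $i$, add a qubit with basis $e_0,e_1$. At time $t_a$ insert the unitary
$$\exp\Big(\mathrm i\sqrt\lambda\,S_i\otimes\begin{pmatrix}0&\overline{h_a}\\h_a&0\end{pmatrix}\Big),$$
and then take the $(e_0,e_0)$ matrix element in the qubit. When the exponentials are expanded, odd orders vanish. Orders zero and two give $1-\lambda L$. The higher orders are monomials in the $S_i(t_a)$, with coefficients of total modulus at most $C_L\lambda^2$. Thus $R$ is an absolutely convex combination of this compressed insertion and of such monomials.

Choose one of these terms at each site. Each qubit is used on only one fold, and the evolution along a fold is unitary. So the whole operator inserted along each fold is a compression of a unitary, and has norm at most one. Now apply (2.1). ∎

**Lemma 4.** *Fix a finite set of tests. Let $Q$ be a product of $l$ defects, of tests from this set, and of factors $2g(x)$, with total degree at most $d\le N$. Then*
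$$|\Lambda(Q)|\le(C\eta)^l\mathcal Z(b),\qquad\eta=\sqrt{d/N}+|\beta-\beta_0|.$$

*Proof.* We induct on $l$. The case $l=0$ is Lemma 3. Otherwise write $Q=\mathcal E(x)P$ and apply Lemma 1 to $f(x)P$.

The term $r=0$ cancels the integral in $\mathcal E(x)$, up to $P$ times a polynomial of degree $q$ and mass $O(N^{-1}+|\beta-\beta_0|)=O(\eta)$.

For $r\ge1$, Leibniz's rule gives at most $d^r$ terms, each with coefficient $O(N^{-r})$. In each term at most $r$ factors of $P$ are differentiated, and they become polynomials of bounded mass. The total degree is still at most $d$. If $i\le r$ of the differentiated factors are defects, then $l-1-i$ defects remain, and $(d/N)^r\le\eta^{1+i}$.

Hence
$$|\Lambda(Q)|\le C_1\sum_{i<\min(q,l)}\eta^{1+i}(C\eta)^{l-1-i}\mathcal Z(b),$$
with $C_1$ independent of $C$. Take $C\ge\max(1,qC_1)$. ∎

**Proposition 5.** *For every $\beta_0\ge0$ and $\varepsilon\in(0,1)$ there are $c,C>0$ such that, on the straight contour,*
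$$\Big|\Lambda\Big(\prod_{a=1}^k(g-G_{\beta_0})(x_a)\Big)\Big|\le C\varepsilon^k\mathcal Z(b)\qquad\text{for }|\beta-\beta_0|\le c,\ k\le cN.$$

*Proof.* Folds carrying no insertions cancel. So we may work on the contour of §3, with all $x_a$ outside the folds. Put $F=g-G_{\beta_0}$ there.

*A Banach algebra.* Let $\mathcal U$ be the set of finite sums $\sum_iP_iR_i$, where each $R_i$ is a product of tests, possibly empty, and the $P_i$ have total mass at most $1$. This set is absolutely convex, absorbing, and closed under products. Let $\mathcal I$ be the ideal of finite sums of polynomials
$$\int\mathcal E(x_0)\prod_{a=1}^kg(x_a)\,d\mu(x_0,\dots,x_k).$$
Then
$$\|P\|_*=\inf\{\lambda>0:P\in\lambda\mathcal U+\mathcal I\}$$
is a submultiplicative seminorm on the algebra of all polynomials. Its separated completion $\mathcal B$ is a commutative Banach algebra, independent of $N$ and $\beta$.

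Change one time variable at a time in the definition of $\mathcal E$, using antisymmetry for the second variable. This gives
$$f(x)-f(x')=(\text{a signed sum of four defects})+P_{x,x'},\tag{4.1}$$
where $P_{x,x'}$ has degree $q$ and mass at most $C|x-x'|$.

*Its characters.* Let $\chi$ be a character of $\mathcal B$, so that $|\chi(P)|\le\|P\|_*$. Put $g_\chi(x)=\chi(g(x))$. Then $|g_\chi|\le\frac12$, and $g_\chi\in G_0+X$ by (4.1).

Write any polynomial $P$ in terms of $f$, move each argument to the nearest point of a fine grid, and telescope using (4.1). This shows that $P$ is the $\|\cdot\|_*$-limit of its discretizations. Consequently $\chi(P)=P(g_\chi)$.

In particular, all defects vanish at $g_\chi$, and $|1-\lambda L(g_\chi)|\le1+C_L\lambda^2$. Letting $\lambda\downarrow0$ gives $\operatorname{Re}L(g_\chi)\ge0$. By Proposition 2, $\chi(F(x))=0$. Gelfand's formula now gives
$$\|F(x)^n\|_*^{1/n}\to0\quad\text{for every }x\text{ outside the folds}.\tag{4.2}$$
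This also holds trivially if $\mathcal B=0$.

*Return to finite $N$.* By (4.1) there is a finite set $\mathcal X$ of points outside the folds such that every $F(x)$ can be written as
$$F(x)=F(x')+E+P.\tag{4.3}$$
Here $x'\in\mathcal X$, $E$ is a signed sum of four defects, and $P$ has degree $q$ and mass at most $\varepsilon$. By (4.2) there is an $n$ such that
$$F(x')^n=\varepsilon^nU_{x'}+I_{x'},\qquad U_{x'}\in\mathcal U,\ I_{x'}\in\mathcal I\qquad(x'\in\mathcal X).\tag{4.4}$$
Fix representations of these finitely many polynomials. They involve finitely many tests and have bounded degree.

Expand $\prod_aF(x_a)$ using (4.3). In each term, group equal factors $F(x')$ into $n$th powers, leaving fewer than $n|\mathcal X|$ factors of mass at most $1$. Expand the powers using (4.4). We obtain at most $6^k$ terms, each of degree at most $C_2k$.

Apply Lemma 4 with $\eta\le\sqrt{C_2c}+c$. In the resulting bound, each $P$ contributes at most $\varepsilon$, and each $\varepsilon^nU_{x'}$ at most $\varepsilon^n$. Each $E$ and each $I_{x'}$ contributes at most $C_3\eta$, which is less than $\varepsilon^n$ for small $c$. The total is at most $6^k\varepsilon^{k-n|\mathcal X|}\mathcal Z(b)$. Replace $\varepsilon$ by $\varepsilon/6$. ∎

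## 5. The expansion near a regular point

From now on the contour is straight. We write $\circ$ for composition of kernels on $[0,1]$ and put $\Sigma=\beta^2G^{q-1}$. Functions on $\Delta$ are extended antisymmetrically and antiperiodically. The Schwinger–Dyson equation reads $G=G_0+G_0\circ\Sigma\circ G$. Since convolution operators commute,
$$(1-G_0\circ\Sigma)^{-1}=1+G\circ\Sigma,\qquad(1+G\circ\Sigma)\circ G_0=G.$$
For antisymmetric $F$ we have $WF=G\circ F\circ G$, and so $KF=G\circ(VF)\circ G$.

**Lemma 6.** *For real $\beta$, $K_\beta$ has no nonzero translation-invariant fixed vector. The map $\beta\mapsto G_\beta$ extends holomorphically, in the uniform norm, to a complex neighbourhood of $\mathbb R$.*

*Proof.* The first claim is the linearization of He's uniqueness argument. The antiperiodic Fourier coefficients $\widehat G$ are purely imaginary. If $F=KF$ is translation invariant, then Parseval's identity gives
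$$\int V|F|^2=\sum\widehat G^{\,2}\,|\widehat{VF}|^2\le0.$$
Since $V\ge0$, we get $VF=0$ and hence $F=0$.

Now consider the map $f\mapsto f-\beta^2G_0*g^{q-1}*g$ on continuous odd antiperiodic functions. Its derivative at $g=G_\beta$ is $(1-G_0\circ\Sigma)(1-K)$. This is invertible by the first claim and the compactness of $K$. Apply the holomorphic implicit function theorem and the continuity of $\beta\mapsto G_\beta$. ∎

Call $\beta_0\ge0$ *regular* if $1-K_{\beta_0}$ is invertible on $L^2(\Delta)$. Near such a point, $(1-K)^{-1}=1+B$, where $B=K+K(1-K)^{-1}K$ has a bounded kernel that is holomorphic in $\beta$. Put
$$F=g-G_\beta,\qquad m_k(x_1,\dots,x_k)=\Lambda\Big(\prod_aF(x_a)\Big),\qquad m_0=\mathcal Z(\beta).$$
Norms of these functions are supremum norms.

**Proposition 7.** *Let $\beta_0$ be regular. For $\beta$ in a disc about $\beta_0$ and all large $N$,*
$$|\mathcal Z(\beta)|\ge\tfrac12e^{-CN|\operatorname{Im}\beta|}\mathcal Z(b).\tag{5.1}$$
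*The normalized moments $\omega_k=m_k/\mathcal Z(\beta)$ satisfy*
$$\|\omega_k\|\le C\quad(k\le cN),\qquad\|\omega_k\|\le C_kN^{-k/2}\quad(k\text{ fixed}).\tag{5.2}$$
*Each $\omega_k$ has a uniform asymptotic expansion in powers of $1/N$, with coefficients holomorphic in $\beta$. In particular,*
$$N\omega_2\to\mathcal C_\beta:=(1-K)^{-1}KW=BW.\tag{5.3}$$

*Proof.* Applying $1+G\circ\Sigma$ to Lemma 1 gives
$$\Lambda(F(t,s)P)=\beta^2\!\iint G(t,v)\,\Lambda\Big(g(u,s)\Big[(\alpha_0g^{q-1}-G^{q-1})(v,u)\,P+\sum_{r\ge1}\alpha_rg(v,u)^{q-1-r}\nabla^r_{vu}P\Big]\Big)dv\,du.\tag{5.4}$$
Take $P=\prod_{a=2}^kF(x_a)$, substitute $g=G+F$, and write $\alpha_0=1+O(1/N)$. The part of $(g^{q-1}-G^{q-1})(v,u)\,g(u,s)$ that is linear in $F$ produces $K$ acting on the first variable of $m_k$. Move it to the left and invert $1-K$. For $k\ge1$ we get
$$m_k=\sum_{l=1}^{q-1}A_{k,l}\,m_{k+l}+\frac1N\sum_{l=-\min(q,k)}^{q-1}A'_{k,l}\,m_{k+l}.\tag{5.5}$$
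The operators are bounded and holomorphic in $\beta$. The $A_{k,l}$ do not depend on $N$, and the $A'_{k,l}$ are polynomials in $1/N$.

There are at most $k^r$ terms in $\nabla^r_{vu}P$, and each retains $k-1-r$ centred factors. So, with $C$ independent of $k$,
$$\|m_k\|\le C\sum_{l=1}^{q-1}\|m_{k+l}\|+\frac CN\sum_{l=-1}^{q-1}\|m_{k+l}\|+C\sum_{1\le r<\min(q,k)}\Big(\frac kN\Big)^r\sum_{l=-1-r}^{q-1}\|m_{k+l}\|.\tag{5.6}$$

Let $n=\lfloor cN\rfloor$. Call a positive sequence a *barrier* if substituting it on the right of (5.6) gives at most half of its $k$th term, for all $1\le k\le n$. Fix $\theta\in(0,1)$ with $Cq\theta\le\frac14$. Then $\theta^k$ is a barrier if $c$ is small. So is
$$\rho_k=(A^2/N)^{k/2}\sqrt{k!},$$
if $A$ is chosen large and then $c$ small. Indeed, $\rho_{k+1}\le\theta\rho_k$ for $k<n+q$, while
$$\frac{\rho_{k-1}}{N\rho_k}\le\frac1A,\qquad\Big(\frac kN\Big)^r\frac{\rho_{k-1-r}}{\rho_k}\le\Big(\frac e{A^2}\Big)^{(r+1)/2}.$$

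Apply Proposition 5 with $\varepsilon=\theta/4$. Decrease $c$ accordingly, and shrink the disc so that also $\|G_\beta-G_{\beta_0}\|\le\theta/4$. Then $\|m_k\|\le C(\theta/2)^k\mathcal Z(b)$ for $k<n+q$. Hence the inequality
$$\|m_k\|\le\rho_k|\mathcal Z(\beta)|+C2^{-n}\theta^k\mathcal Z(b)\tag{5.7}$$
holds for $k=0$ and for $n<k<n+q$.

The right side of (5.7) is a barrier. If the largest ratio of the left side to the right side exceeded $1$, it would be attained at some $1\le k\le n$, and (5.6) would bound it by half of itself. So (5.7) holds for all $k\le n$.

By (2.3) and (5.7), the function $h(y)=|\mathcal Z(b+\mathrm iy)|+2^{-n}\mathcal Z(b)$ satisfies $|h'|\le CNh$. Therefore
$$|\mathcal Z(b+\mathrm iy)|\ge(e^{-CN|y|}-2^{-n})\mathcal Z(b).$$
On a smaller disc this gives (5.1), and also $\mathcal Z(b)\le2^{n/2}|\mathcal Z(\beta)|$. Now (5.2) follows from (5.7).

Divide (5.5) by $\mathcal Z(\beta)$ and substitute it into itself repeatedly. Each substitution replaces a term $N^{-i}\omega_k$, $k\ge1$, by terms with a larger value of $k+(q+1)i$. Such a term is $O(N^{-i-k/2})$. So after finitely many steps, every term either contains $\omega_0=1$ or is smaller than a prescribed power of $1/N$. This proves the expansion.

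Finally, take $P=F(y)$ in (5.4), multiply by $N/\mathcal Z$, and use (5.2). Only the linear term and the term $r=1$ survive, so $(1-K)\lim N\omega_2=KW$. ∎

## 6. Every temperature is regular

Since $K_0=0$, the point $0$ is regular. Suppose that some point is not, and let $\beta_c>0$ be the smallest one. We derive a contradiction from reflection positivity.

For $\beta<\beta_c$ we have $(1-K)^{-1}=1+K+\mathcal C_\beta V$. Hence $\|\mathcal C_\beta\|\to\infty$ as $\beta\uparrow\beta_c$. The kernel $\mathcal C_\beta$ is symmetric and satisfies $\mathcal C_\beta=K(W+\mathcal C_\beta)$. Since $K$ convolves with $G$ in both time variables, the functions $\mathcal C_\beta/\|\mathcal C_\beta\|$ are equicontinuous.

Along a sequence $\beta_n\uparrow\beta_c$, they therefore converge uniformly to some $\mathcal C_*$ with
$$\|\mathcal C_*\|=1,\qquad K_{\beta_c}\mathcal C_*=\mathcal C_*.$$

Write $x+u=(t+u,s+u)$. This is an action of $\mathbb R/\mathbb Z$ that commutes with $K$, and $\mathcal C_*(x+u,y+u)=\mathcal C_*(x,y)$. The space $\ker(1-K_{\beta_c})$ is finite dimensional, and by Lemma 6 it contains no nonzero invariant vector. So $u\mapsto\mathcal C_*(x+u,y)$ is a trigonometric polynomial of mean zero.

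For real $\beta<\beta_c$ and $x=(t,s)$ with $0<s<t<\frac12$, define
$$\Xi_x=(N\mathcal Z)^{-1/2}\sum_i\Big[\tfrac12e^{(1/2-t)\beta H}\psi_ie^{(t-s)\beta H}\psi_ie^{s\beta H}-G(x)e^{\beta H/2}\Big].$$
Use the inner product $(\Xi,\Xi')=\mathbb E\operatorname{tr}\Xi^*\Xi'$. For another such pair $y=(t',s')$, put $\check y=(1-s',1-t')$. Separating equal and distinct sites and using (2.1), we get
$$|(\Xi_y,\Xi_x)-(N-1)\omega_2(x,\check y)|\le1.$$

Moreover, $\Xi_{x+u}=e^{-u\beta H}\Xi_xe^{u\beta H}$ is holomorphic in $u$, and its norm depends only on $\operatorname{Re}u$. By Cauchy–Schwarz,
$$|(\Xi_y,\Xi_{x+u})|\le(N-1)\|\omega_2\|+1\qquad\text{for }-s<\operatorname{Re}u<\tfrac12-t.$$

At $\beta=\beta_n$, use (5.3) to choose $N$ so large that $\|(N-1)\omega_2-\mathcal C_{\beta_n}\|\le1$. Divide by $\|\mathcal C_{\beta_n}\|$ and let $n\to\infty$. By Vitali's theorem, $u\mapsto\mathcal C_*(x+u,\check y)$ has a bounded holomorphic extension to this vertical strip. A trigonometric polynomial that is bounded on a vertical line is constant, so this one is zero.

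Thus $\mathcal C_*$ vanishes whenever both time differences lie in $(0,\frac12)$. It is continuous, and invariant under $(t,s)\mapsto(s+1,t)$ in each argument, so it vanishes identically. This contradicts $\|\mathcal C_*\|=1$.

**Proof of (a).** The operator $K_\beta$ has the same nonzero spectrum as the compact self-adjoint operator $V^{1/2}WV^{1/2}$. The top of that spectrum is continuous in $\beta$, equals $0$ at $\beta=0$, and never equals $1$. ∎

**Proof of the expansion in (b).** Let $\Omega$ be the union of the discs of Proposition 7 and their negatives. (The discs are shrunk once more in §8.) They are centred on $\mathbb R$, so $\Omega$ is simply connected.

By (2.3) and Proposition 7, $\mathcal Z'/\mathcal Z$ has an expansion on each disc, with leading term $N\frac\beta q\int G_\beta^q$. The coefficients are odd in $\beta$, because (5.4) depends only on $\beta^2$. They agree on overlaps by uniqueness of asymptotic expansions. Integrate from $\beta=0$, where $\mathcal Z=1$. ∎

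## 7. The constant term

Let $\beta$ be real, and let a dot denote $\partial_\beta$. Put $h=\lim N\omega_1$ and $d(x)=\mathcal C(x,x)$. Since $\alpha_0=1-\binom q2/N+O(N^{-2})$, equation (2.3) gives
$$\dot p_1=-\binom q2\dot p_0+\int_\Delta\big[2\beta G^{q-1}h+(q-1)\beta G^{q-2}d\big].\tag{7.1}$$
Equation (5.4) with $P=1$ gives $(1-K)h=WU+G\circ Y$ on $[0,1]^2$, where
$$U=\beta^2\Big[\binom{q-1}2G^{q-3}d-\binom q2G^{q-1}\Big],\qquad Y(v,s)=\int V(v,u)\,\mathcal C\big((v,u),(u,s)\big)\,du.$$
In particular, $G\circ Y$ is antisymmetric.

Differentiating the Schwinger–Dyson equation gives $\dot G=G\circ\dot\Sigma\circ G=W\dot\Sigma$. Hence $(1-VW)\dot\Sigma=2\beta G^{q-1}$, and
$$\int_\Delta2\beta G^{q-1}h=\int_\Delta\dot\Sigma\,(1-K)h=\int_\Delta\dot G\,U+\frac12\iint\dot\Sigma\,(G\circ Y).\tag{7.2}$$

In the last term insert $\mathcal C(x,\cdot)=G\circ B(x,\cdot)\circ G$, and use $G\circ\dot\Sigma\circ G=\dot G$. That term becomes
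$$\frac12\int_{[0,1]^4}V(v,u)\,B\big((v,u),(v',u')\big)\,G(u,v')\,\dot G(v,u')=\frac12\operatorname{Tr}(B\dot WV).$$
For this equality, note that $B$ is antisymmetric in each pair, so the four terms of $\dot W$ contribute equally.

The terms of (7.1) and (7.2) that contain $d$ add up to
$$\frac12\int_\Delta d\,\dot V=\frac12\operatorname{Tr}(BW\dot V).$$
The remaining terms add up to
$$-\binom q2\Big(\dot p_0+\beta^2\int_\Delta G^{q-1}\dot G\Big)=-\frac12\binom q2\,\partial_\beta(\beta\dot p_0).$$
Therefore $\dot p_1=\frac12\operatorname{Tr}(B\dot K)-\frac{q(q-1)}4\partial_\beta(\beta\dot p_0)$. Since $\partial_\beta\log\det_2(1-K)=-\operatorname{Tr}(B\dot K)$ and $p_1(0)=0$, this proves (1.2). ∎

As a check, (1.2) gives
$$p_1=-\frac{q-1}{2^{q+2}}\beta^2+\frac{(q-1)(2q-1)}{12\cdot4^q}\beta^4+O(\beta^6),$$
which agrees with a direct computation of $\mathbb E\operatorname{tr}H^2$ and $\mathbb E\operatorname{tr}H^4$.

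## 8. The random partition function

As in [KNNS], we use the Wiener chaos expansion $Z=\sum_nZ_n$. The additional ingredient is the following deterministic bound, which controls chaoses of order proportional to $N$ at every temperature. It is a multi-time version of the commutation index bound of [ACKK].

**Lemma 8.** *For each $\varepsilon\in(0,\frac12]$ there is $c>0$ such that the following holds for all large $N$, all $1\le r\le cN$, and every $J$. If $\operatorname{Re}z_a\ge0$ and $\sum_a\operatorname{Re}z_a=b$, then*
$$M^{-r}\sum_{A_1,\dots,A_r}\big|\operatorname{tr}(e^{z_1H}\Psi_{A_1}\cdots e^{z_rH}\Psi_{A_r})\big|^2\le2\varepsilon^rZ(b)^2.$$

*Proof.* Let $\varrho$ be a density matrix that commutes with the parity operator $\psi_1\cdots\psi_N$. Then $\operatorname{Tr}\varrho\psi_S=0$ for odd $|S|$. For $x>0$ it follows that
$$\sum_Sx^{|S|}|\operatorname{Tr}\varrho\psi_S|^2=\operatorname{Tr}\Big[(\varrho\otimes\varrho)\prod_i(1+\mathrm ix\,\psi_i\otimes\psi_i)\Big]\le(1+x^2)^{N/2}.$$
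(Two-copy bounds of this kind are known; see [TS, Lemma A.1], which credits Leone and Bittel.) Taking $x=e^{\pm\varepsilon}$ gives
$$2^{-N/2}\sum_{S:\ |N-2|S||\ge\varepsilon N}|\operatorname{Tr}\varrho\psi_S|^2\le2e^{-\varepsilon^2N/4}.$$

The channel $\Phi(\varrho)=M^{-1}\sum_A\Psi_A\varrho\Psi_A$ multiplies $\psi_S$ by
$$M^{-1}\sum_A(-1)^{|A\cap S|}=(1-2|S|/N)^q+O(1/N).$$
Since the $\psi_S$ are orthogonal, for large $N$ we get
$$\|\Phi(\varrho)\|_{\rm HS}\le\varepsilon\|\varrho\|_{\rm HS}+2e^{-\varepsilon^2N/8}.\tag{8.1}$$

Now view the traces in the lemma as an $\ell^2$-valued holomorphic function of $(z_a)$. By the three-lines theorem, the supremum of its norm over the imaginary parts is log-convex in the real parts. By this and cyclicity, we may assume that $\operatorname{Re}z_1=b$ and the other real parts vanish.

Expand the trace in joint eigenvectors $w$ of $H$ and parity. By convexity, it suffices to bound
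$$M^{-r}\sum_{A_1,\dots,A_r}|\langle w,U_1\Psi_{A_1}\cdots U_r\Psi_{A_r}w\rangle|^2=\langle w,\varrho_rw\rangle\le\|\varrho_r\|_{\rm HS},$$
where the $U_a$ are unitaries commuting with parity. Here $\varrho_r$ is obtained from $ww^*$ by $r$ applications of $\Phi$, alternating with unitary conjugations. By (8.1),
$$\|\varrho_r\|_{\rm HS}\le\varepsilon^r+4e^{-\varepsilon^2N/8}\le2\varepsilon^r$$
for $r\le cN$. ∎

Fix $\beta_0\ge0$ and let $\beta$ lie in the disc of Proposition 7. Write $\|\cdot\|_p$ for the $L^p$ norm in $J$, and put $\sigma=N^{1-q/2}$.

**Low chaoses.** We have
$$Z_n=\frac{(\beta\varkappa)^n}{n!}\sum_{A_1,\dots,A_n}:\!J_{A_1}\cdots J_{A_n}\!:\int_{[0,1]^n}\langle\Psi_{A_1}(t_1)\cdots\Psi_{A_n}(t_n)\rangle\,dt,\tag{8.2}$$
where the colons denote Wick products.

Let $k=qn/2\le cN$. For $\mathbf i\in\{1,\dots,N\}^{2k}$, let $\pi(\mathbf i)$ count the pairings that match only equal indices. By (2.2) and (5.2), the bracket in (8.2) has modulus at most $\pi(\mathbf i)C^n|\mathcal Z(\beta)|$, where $\mathbf i$ lists the elements of $A_1,\dots,A_n$.

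For independent standard Gaussian vectors $\mathbf g,\mathbf g'\in\mathbb R^N$,
$$\sum_{\mathbf i}\pi(\mathbf i)^2=\mathbb E(\mathbf g\cdot\mathbf g')^{2k}=(2k-1)!!\,N(N+2)\cdots(N+2k-2)\le(6kN)^k.$$
Therefore, for $1\le n\le\delta N$,
$$\frac{\|Z_n\|_2^2}{|\mathcal Z(\beta)|^2}\le\frac{C^n(nN)^{qn/2}}{n!\,N^{(q-1)n}}\le\Big(C'\Big(\frac nN\Big)^{q/2-1}\Big)^n.\tag{8.3}$$
Fix $\delta>0$ so small that, in this range, the last expression at least halves whenever $n$ increases by one.

**High chaoses.** By Duhamel's formula, Minkowski's inequality, Lemma 8 and $\varkappa^2M\le N$,
$$\sum_nn(n-1)\cdots(n-r+1)\|Z_n\|_2^2=\mathbb E\sum_{A_1,\dots,A_r}|\partial_{A_1}\cdots\partial_{A_r}Z|^2\le2(\varepsilon|\beta|^2N)^r\,\mathbb EZ(b)^2.$$
Choose $\varepsilon$ so that $4\varepsilon|\beta|^2\le\delta$ on the disc. Take $r=\lfloor c'N\rfloor$, with $c'\le\delta/2$ small enough for Lemma 8. Then
$$\sum_{n>\delta N}\|Z_n(\beta)\|_2^2\le2^{1-r}\,\mathbb EZ(b)^2.\tag{8.4}$$

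At $\beta=b$, (8.3) and (8.4) together give $\mathbb EZ(b)^2\le C\mathcal Z(b)^2$. By (5.1), after shrinking the disc, the right side of (8.4) is at most $e^{-cN}|\mathcal Z(\beta)|^2$. Put
$$Y=\frac Z{\mathcal Z}-1,\qquad Y_n=\sum_{1\le i<n}\frac{Z_i}{\mathcal Z}.$$
For every fixed $n$, we have shown that locally uniformly on $\Omega$,
$$\|Y-Y_n\|_2\le C_n\sigma^{n/2}.\tag{8.5}$$

**Proof of (c).** By (2.2), $Z_1=0$, and only $A_1=A_2$ contributes to $Z_2$. Also, $\beta\mathcal Z'=\sum_A\mathbb E\,\partial_A^2Z$, and the summands are equal. As in [KNNS], it follows that
$$\frac{Z_2}{\mathcal Z}=\frac{\beta\mathcal Z'}{\sqrt{2M}\,\mathcal Z}\,\xi_N=\sigma\big(s(\beta)+O(1/N)\big)\xi_N.$$
Together with (8.5) for $n=3$ and $\sigma\le1/N$, this gives (1.3) without the supremum, locally uniformly in $\beta$.

For holomorphic $\phi$ we have $\sup_D|\phi|^p\le C\int_{D'}|\phi|^p$, where $D'\subset\Omega$ is a compact neighbourhood of $D$. This gives (1.3). A similar passage from second moments to zeros is used in [Z].

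By Gaussian hypercontractivity, $\|Y_n\|_p\le C_{n,p}\sigma$. Combining this with (8.5), the same supremum bound and Markov's inequality gives
$$\mathbb P\Big(\sup_D|Y_n|>\tfrac14\ \text{ or }\ \sup_D|Y-Y_n|>\tfrac14\Big)\le C_n\sigma^n.\tag{8.6}$$
Outside this event $|Y|\le\frac12$ on $D$, so $Z$ has no zero there. ∎

**Proof of (d).** For real $\beta$, Jensen's inequality gives $Z\ge1$. Since $\mathcal Z\le e^{CN}$, we get $|\log(1+Y)|\le CN+|Y|$. Use this and Cauchy–Schwarz on the event in (8.6), and Taylor's formula outside it. This gives
$$\mathbb E\log Z-\log\mathcal Z=\sum_{l=1}^{n-1}\frac{(-1)^{l-1}}l\,\mathbb EY_n^l+O(N\sigma^{n/2}).\tag{8.7}$$

Extend $J$ to an antisymmetric tensor, with covariance $\mathbb EJ_{i_1\dots i_q}J_{i'_1\dots i'_q}=\det[\delta_{i_ai'_{a'}}]$. By (8.2) and (2.2), $Z_i/\mathcal Z$ is $\varkappa^i$ times a finite linear combination of Wick-ordered complete contractions of $J^{\otimes i}$. The coefficients have expansions in $1/N$ by Proposition 7.

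The expectation of a product of such contractions is a polynomial in $N$, and it vanishes when the total degree in $J$ is odd. Since $\varkappa^2$ is a constant multiple of $N^{1-q}$, each $\mathbb EY_n^l$ has an expansion in integer powers of $1/N$. As $n$ is arbitrary in (8.7), so does $\mathbb E\log Z$.

For $n\ge3$ we have $\mathbb EY_n=0$, $\mathbb EY_n^2=(s(\beta)^2+o(1))\sigma^2$, and $\mathbb EY_n^l=O(\sigma^3)$ for $l\ge3$. This identifies the first term of $\mathbb E\log Z-\log\mathcal Z$ as $-\frac12s(\beta)^2N^{2-q}$.

Finally, (1.3) now shows that $\sigma^{-1}(\log Z-\mathbb E\log Z)-s(\beta)\xi_N\to0$ in probability. The classical central limit theorem for $\xi_N$ completes the proof. ∎
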